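\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\fp}{\mathfrak p}
\newcommand{\kin}{\mathrm{kin}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Alfv\'en wave turbulence in the large-box limit]{Turbulence of viscous Alfv\'en waves in the large-box limit: global existence and breakdown of the kinetic equation}
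\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional incompressible MHD system with viscosity and resistivity $\mu$ on $Q_L=[-L,L]^3$, near a uniform magnetic field, for homogeneous Gaussian data of amplitude $\e$. Such data fill the box, so the two families of Alfv\'en waves never separate. This is the setting of weak Alfv\'en wave turbulence, whose standard description is the kinetic equation of Galtier, Nazarenko, Newell and Pouquet. We assume $L\geq\mu^{-1}$ and $\kappa:=\e^2/\mu\leq(\log L)^{-24}$, which allows the lifetime $\mu^{-1}$ of the waves to come within a logarithmic factor of the kinetic time $\e^{-2}$. There are three results:
\begin{enumerate}
\item {\bf Global existence:} With overwhelming probability the solution is global and smooth.
\item {\bf Kinetic limit:} The energy spectrum has an expansion to all orders in $\kappa$. Its coefficients converge in the large-box limit, and up to order $\kappa^2$ they are those of the kinetic equation.
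\item {\bf Breakdown:} The kinetic equation is false at order $\kappa^3$. In an explicit example, the energy that reaches a given band of wave numbers exceeds the kinetic prediction by a factor arbitrarily close to $8/5$.
\end{enumerate}
The proof counts collisions of wave packets along the characteristics. Since Alfv\'en waves have only two velocities, any two packets of one family cross the same packets of the other. The resulting interference survives the limit and is absent from the kinetic equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A conducting fluid in a strong magnetic field carries two families of Alfv\'en waves, which travel along the field in opposite directions. Waves of the same family do not interact, so every nonlinear effect comes from collisions between the families. If the disturbance is localized, the two families meet once and separate. This mechanism underlies the mathematical stability theory of Alfv\'en waves.

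In the solar wind, and in simulations on periodic boxes, the waves instead fill the domain. Each packet then undergoes a long succession of weak collisions, and energy moves towards small scales. The large-box limit is used in physics to describe this cascade by a closed kinetic equation for the energy spectrum. In this paper we carry out that limit for the MHD system and determine the order at which the kinetic equation stops being correct.

\subsection{Problem formulation and literature review}

Let $B_0=e_3$ be the background field. In terms of the velocity $v$ and the magnetic field $b$, the Els\"asser fluctuations $z_\pm=v\pm(b-B_0)$ satisfy
\begin{equation}\label{MHD}
\p_tz_\pm\mp\p_3z_\pm+z_\mp\cdot\nabla z_\pm-\mu\Delta z_\pm=-\nabla p,\qquad \operatorname{div}z_\pm=0,\qquad t>0,\ x\in Q_L,
\end{equation}
with periodic boundary conditions. We write $f=\sum_{k\in\Z_L^3}\hat f(k)e^{ik\cdot x}$, where $\Z_L^3=\frac\pi L\Z^3$, and we set $P_k=I-k\otimes k/|k|^2$.

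Fix two {\it admissible spectra} $\Phi^0_\pm\in C_c^\infty(\R^3\setminus\{0\})$. By this we mean functions with values in the nonnegative Hermitian $3\times3$ matrices such that $\Phi^0_\pm(k)k=0$ and $\Phi^0_\pm(-k)=\overline{\Phi^0_\pm(k)}$. Let $\zeta_+,\zeta_-$ be independent, real, centered Gaussian fields, and take
\begin{equation}\label{data}
z_\pm|_{t=0}=\e\zeta_\pm,\qquad \E\big[\hat\zeta_\pm(k)\hat\zeta_\pm(k')^*\big]=(2L)^{-3}\Phi^0_\pm(k)\,\delta_{kk'}.
\end{equation}
These data have amplitude $\e$, energy of order $\e^2L^3$ and Reynolds number $\e/\mu$. We introduce
\[
\kappa=\e^2/\mu,\qquad \tau=\mu t,
\]
so that $\kappa\tau=\e^2t$ is time measured in kinetic units.

Weak turbulence theory predicts that the spectral tensors of $z_\pm/\e$ solve
\begin{equation}\label{WKE}
\p_\tau\Phi_\sigma+2|k|^2\Phi_\sigma=\kappa\,\mathcal Q_\sigma(\Phi_{-\sigma},\Phi_\sigma),\qquad\Phi_\sigma|_{\tau=0}=\Phi^0_\sigma,\qquad\sigma=\pm,
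\end{equation}
where
\begin{equation}\label{Q}
\begin{aligned}
\mathcal Q_\sigma(\Psi,\Phi)(k)&=\int_{\R^3}2\operatorname{Re}D_\sigma(q_3)\,\big(k\cdot\Psi(q)k\big)P_k\Phi(k-q)P_k\,\frac{dq}{(2\pi)^3}-\Gamma(k)\Phi(k)-\Phi(k)\Gamma(k)^*,\\
\Gamma(k)&=\int_{\R^3}D_\sigma(q_3)\,\big(k\cdot\Psi(q)k\big)P_kP_{k-q}P_k\,\frac{dq}{(2\pi)^3},\qquad
D_\sigma(q_3)=\frac\pi2\delta(q_3)-i\sigma\,\mathrm{p.v.}\frac1{2q_3}.
\end{aligned}
\end{equation}
This is the equation of Galtier, Nazarenko, Newell and Pouquet \cite{GNNP}, written for the tensor instead of its scalar components and with the viscous term retained. On a given interval of $\tau$ and for small $\kappa$, it has a solution given by a convergent series $\Phi^{\kin}_\sigma=\sum_{j\geq0}\kappa^j\Phi^{\kin}_{\sigma,j}$; see Lemma \ref{lem:WKE}.

For localized data on $\R^3$, global stability of Alfv\'en waves was proved by Bardos, Sulem and Sulem \cite{BSS} in the ideal case. Uniformly in the viscosity, it was proved by He, Xu and Yu \cite{HXY}, Cai and Lei \cite{CL}, and Wei and Zhang \cite{WZ}. Xu and Zhang \cite{XZ} extended the theory to $Q_L$, for $L$ above a threshold $L_\mu\geq e^{1/\mu}$. They name MHD turbulence and the energy cascade among the reasons to study the large-box limit, and their paper is our starting point. All of these results rely on spatial decay of the data and do not apply to \eqref{data}.

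The status of \eqref{WKE} has long been debated in physics. Goldreich and Sridhar \cite{GS} argued that the wandering of field lines invalidates perturbation theory. In \cite{GNNP} it is argued that Alfv\'en waves, although nondispersive, do admit an asymptotic closure, because only counter-propagating packets interact. Lithwick and Goldreich \cite{LG} rederived the kinetic equation by neglecting the back-reaction on the opposite family. Schekochihin, Nazarenko and Yousef \cite{SNY} questioned the continuity of the spectrum at $k_3=0$, on which the closure rests.

Rigorous wave turbulence theory has mainly concerned dispersive equations. For the cubic Schr\"odinger equation, the kinetic equation was derived below the kinetic time in \cite{BGHS,CG,DH1} and at the kinetic time by Deng and Hani \cite{DH2}. For equations with derivative nonlinearities see, for example, \cite{DIP,Lu}. We know of no earlier rigorous result on the validity or failure of \eqref{WKE}.

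\subsection{Difficulties, key observations and strategies}

There are three difficulties.
\begin{enumerate}
\item[1).] The waves do not separate. Estimates that ignore the randomness cost a factor $\e/\mu$ at each iteration, and this factor can be nearly $\mu^{-1/2}$.
\item[2).] The nonlinearity contains a derivative. Remainder estimates must therefore hold at all frequencies, and for all time.
\item[3).] The dispersion relation is linear. The usual reason for discarding the diagrams that do not appear in the kinetic equation is not available.
\end{enumerate}
Our approach rests on three corresponding observations.

{\it (1). Collisions can be counted in physical space.} In a term of the Duhamel expansion, the collision times are linear functions of the initial heights $x_3$ of the packets. Gaussian pairing forces these heights to coincide in pairs. Thus $2n$ time integrations of length $\mu^{-1}$ contribute only $\mu^{-n}$, and the effective parameter is $\kappa$.

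{\it (2). The count is scale invariant.} A perturbation of frequency $|k|\gg1$ pays $\e|k|$ at each collision, but it lives only for a time $(\mu|k|^2)^{-1}$. The same count again gives $\kappa$ per pair of collisions. This controls high powers of the linearized operator.

{\it (3). Recollisions are not rare.} Two packets of one family and two of the other cross at the four corners of a parallelogram in the $(t,x_3)$ plane. An influence can pass from the bottom corner to the top corner along either side, and the two contributions interfere. This requires four packets, so it first appears at order $\kappa^3$.

The expansion in trees and couples, the notion of a regular couple, and the use of high powers of the linearized operator follow \cite{DH1,DH2}. The third observation is a wave analogue of Uchiyama's discovery \cite{U} that recollisions obstruct the Boltzmann--Grad limit for particles with finitely many velocities.

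\subsection{The characteristic geometry of the expansion}\label{sec:geom}

Put $z_\sigma=\e u_\sigma$ and $S_\sigma(t)=e^{\mu t\Delta+\sigma t\p_3}$, and let $\mathbb P$ be the Leray projector. Then \eqref{MHD}--\eqref{data} becomes
\begin{equation}\label{mild}
u_\sigma=S_\sigma(t)\zeta_\sigma+B_\sigma(u_\sigma,u_{-\sigma}),\qquad
B_\sigma(f,g)(t)=-\e\int_0^tS_\sigma(t-s)\,\mathbb P\sum_j\p_j(g^jf)(s)\,ds.
\end{equation}

A {\it tree} of sign $\sigma$ is either a single {\it leaf} of sign $\sigma$, or an ordered pair $(\cT_1,\cT_2)$ of trees of signs $\sigma,-\sigma$, joined at a new {\it vertex} of sign $\sigma$. We set $u_\cT=S_\sigma(t)\zeta_\sigma$ in the first case and $u_\cT=B_\sigma(u_{\cT_1},u_{\cT_2})$ in the second. The number of vertices is denoted by $|\cT|$. There are at most $4^n$ trees of a given sign with $|\cT|=n$, and each has $n+1$ leaves. Leaves and vertices are called {\it nodes}. A node $v$ has sign $\sigma_v$ and parent $v^+$.

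Each leaf $\ell$ starts a {\it line}, also denoted by $\ell$, which goes up the tree for as long as it enters vertices as the first argument. One line, the {\it root line}, reaches the top. Every other line $\ell$ ends at a vertex $a(\ell)$, where it is {\it absorbed} by a line $m(\ell)$ of opposite sign. The map $a$ is a bijection from the non-root lines to the vertices.

In $u_\cT(t)$ each vertex carries a time $t_v$ with $0<t_v<t_{v^+}$. We put $t_\ell=0$ for leaves, $t_{v^+}=t$ for the top node, and $d_v=t_{v^+}-t_v$. The packet of the leaf $\ell$ starts at height
\[
W_\ell=\sum_{v\succeq\ell}\sigma_vd_v
\]
above the point of observation, where the sum is over $\ell$ and its ancestors. Comparing the paths of $\ell$ and $m(\ell)$, we find
\begin{equation}\label{W}
W_\ell=\sigma t\quad\text{for the root line},\qquad W_\ell-W_{m(\ell)}=2\sigma_\ell\,t_{a(\ell)}\quad\text{for the other lines}.
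\end{equation}
Thus the times $t_v$ and the heights of the non-root lines determine each other.

A {\it couple of order $n$} consists of two trees of the same sign with $2n$ vertices in total, together with a partition of their $2n+2$ leaves into {\it pairs} $\fp=\{\ell,\ell'\}$ of equal sign. A couple is {\it leading} if its two root lines form a pair. A leading couple is {\it regular} if, for every other pair, the lines absorbing its two members belong to one and the same pair.

\subsection{Main results}

\subsubsection{Global well-posedness}

\begin{theorem}[Global existence]\label{thm1}
Let $\Phi^0_\pm$ be admissible and let $A\geq1$. There exists $L_0$, depending only on $\Phi^0_\pm$ and $A$, with the following property. If
\begin{equation}\label{regime}
0<\mu\leq1,\qquad L\geq\max\{L_0,\mu^{-1}\},\qquad0<\e\leq\mu^{1/2}(\log L)^{-12},
\end{equation}
then there is an event $\Omega$ of probability at least $1-L^{-A}$ on which \eqref{MHD}--\eqref{data} has a unique global smooth solution. Moreover, for all $t\geq0$,
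\begin{equation}\label{stab}
\E\Big[1_\Omega\big\|z_\pm(t)-\e S_\pm(t)\zeta_\pm\big\|_{L^\infty(Q_L)}\Big]\leq\e\big(\kappa^{1/4}\jb{\mu t}^{-1/2}+L^{-A}\big).
\end{equation}
\end{theorem}

\begin{remark}
The box may be of polynomial size in $\mu^{-1}$. The Reynolds number can then be as large as $\mu^{-1/2}$, up to logarithms. Unlike in \cite{XZ}, the data have no spatial decay. In exchange they are random, and their amplitude depends on $\mu$.
\end{remark}

\subsubsection{Kinetic dynamics}

For $\varphi\in C_c^\infty(\R^3)$, we test the spectral tensor of the solution, and any function $\Phi$ of $k$, by
\[
\Phi^L_\sigma[\varphi](\tau)=\e^{-2}\,\E\Big[1_\Omega\sum_{k\in\Z_L^3}\varphi(k)\,\hat z_\sigma(\tau/\mu,k)\,\hat z_\sigma(\tau/\mu,k)^*\Big],\qquad
\Phi[\varphi]=\int_{\R^3}\varphi\,\Phi\,\frac{dk}{(2\pi)^3}.
\]

\begin{theorem}[Kinetic limit]\label{thm2}
In the setting of Theorem \ref{thm1}, fix $\tau>0$, $\varphi\in C_c^\infty(\R^3)$ and an integer $J\geq0$.
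\begin{enumerate}
\item There are matrices $\Phi^{L,\mu}_{\sigma,j}[\varphi](\tau)$, independent of $\e$, such that for large $L$
\begin{equation}\label{expansion}
\Big|\Phi^L_\sigma[\varphi](\tau)-\sum_{j=0}^J\kappa^j\,\Phi^{L,\mu}_{\sigma,j}[\varphi](\tau)\Big|\leq C\big(\kappa^{J+1}+L^{-A/2}\big).
\end{equation}
The constant $C$ does not depend on $\e,\mu,L$.
\item As $\mu\to0$ and $\mu L\to\infty$, each $\Phi^{L,\mu}_{\sigma,j}[\varphi](\tau)$ converges to a limit $\Phi_{\sigma,j}[\varphi](\tau)$.
\item For $j=0,1,2$ we have $\Phi_{\sigma,j}[\varphi](\tau)=\Phi^{\kin}_{\sigma,j}[\varphi](\tau)$.
\end{enumerate}
\end{theorem}

The agreement stops at the next order. Let $\psi\in C_c^\infty(\R^3)$ be radial, nonnegative, nonzero and supported in the unit ball. Set $k^\perp=(-k_2,k_1,0)$ and, for $0<\delta<\frac1{16}$,
\begin{equation}\label{example}
\Phi^0_+(k)=\sum_\pm\psi\Big(\frac{k\pm e_1}\delta\Big)k^\perp\otimes k^\perp,\qquad
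\Phi^0_-(k)=\sum_\pm\psi\Big(\frac{k\pm e_2}\delta\Big)k^\perp\otimes k^\perp.
\end{equation}
These are shear Alfv\'en waves with perpendicular polarizations, a random version of the collision studied in \cite{HN}. Let $k_*=(2,2,0)$. Choose $\varphi_*\in C_c^\infty(B(k_*,\frac12))$ with $0\leq\varphi_*\leq1$ and $\varphi_*=1$ on $B(k_*,\frac14)$.

\begin{theorem}[Breakdown of the kinetic equation]\label{thm3}
Take the spectra \eqref{example}, $A=8$ and $\tau>0$. Along any sequence of parameters satisfying \eqref{regime}, with $\mu\to0$, $\mu L\to\infty$ and $\kappa\geq L^{-1}$, we have for all sufficiently small $\delta$
\[
\frac{\tr\Phi^L_+[\varphi_*](\tau)}{\tr\Phi^{\kin}_+[\varphi_*](\tau)}\longrightarrow\mathcal R_\delta(\tau):=\frac{\tr\Phi_{+,3}[\varphi_*](\tau)}{\tr\Phi^{\kin}_{+,3}[\varphi_*](\tau)}>1.
\]
More precisely, with $\Sigma_\tau=\{s,\alpha,\beta>0:\ s+\alpha+\beta<\tau\}$,
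\begin{equation}\label{ratio}
\lim_{\delta\to0}\mathcal R_\delta(\tau)=1+\frac35\cdot\frac{\int_{\Sigma_\tau}e^{8(s+\alpha+\beta)}e^{-2\alpha-2\beta}\,ds\,d\alpha\,d\beta}{\int_{\Sigma_\tau}e^{8(s+\alpha+\beta)}e^{-4\alpha}\,ds\,d\alpha\,d\beta},
\end{equation}
and the right-hand side tends to $8/5$ as $\tau\to0$.
\end{theorem}

\begin{remark}
(1). The energy in the band is of order $\kappa^3$, and the kinetic equation gets its leading coefficient wrong. For $\kappa=(\log L)^{-24}$ the error is at least $c(\log L)^{-72}$. This rules out, in the regime \eqref{regime}, an approximation by \eqref{WKE} with error $O(L^{-c})$, the type of rate known for the Schr\"odinger equation \cite{DH2}.

(2). The discrepancy is not caused by viscosity. It is largest as $\tau\to0$, when damping is negligible.

(3). The failure is generic. The difference $\Phi_{+,3}[\varphi_*]-\Phi^{\kin}_{+,3}[\varphi_*]$ is a homogeneous polynomial of degree four in $(\Phi^0_+,\Phi^0_-)$. If we add $\lambda>0$ times \eqref{example} to any admissible spectra, the difference is therefore nonzero for all but at most four values of $\lambda$.

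(4). We do not reach the kinetic time itself: $\kappa$ must be logarithmically small. The case of fixed $\kappa$, and the ideal case $\mu=0$, remain open.
\end{remark}

\noindent{\bf Notations:} We write $\jb r=(1+|r|^2)^{1/2}$. We fix $R_0\geq1$ such that $\Phi^0_\pm$ are supported in $|k|\leq R_0$. The constants $C,c>0$ may change from line to line. Unless otherwise stated they depend only on $\Phi^0_\pm$. They never depend on $\e,\mu,L$ or on a tree. A subscript $A$ indicates dependence on $A$.

\section{Main A Priori Estimates and Proof of Theorem \ref{thm1}}

\subsection{Preliminary estimates}

We assume $1\leq\mu^{-1}\leq L$ throughout. Let $\chi$ be a smooth even function with compact support, equal to $1$ on the unit ball. For $M\geq1$, let $K(s,y)$ be the kernel on $\R^3$ with symbol $i\xi\otimes P_\xi\,e^{-s|\xi|^2}\chi(\xi/M)$. By Lemma \ref{lem:kernel},
\begin{equation}\label{K1}
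|K(s,y)|\leq C\big(M^{-1}+\sqrt s+|y|\big)^{-4}.
\end{equation}
If $|\cT|=n$, every frequency occurring in $u_\cT$ is at most $(n+1)R_0$. For $M\geq(n+1)R_0$ we therefore have the exact formula
\begin{equation}\label{tree}
u_\cT(t,x)=(-\e)^n\int_{\rm ord}d\mathbf t\int d\mathbf y\ \Big(\bigotimes_vK(\mu d_v,y_v)\Big)\cdot\Big(\bigotimes_\ell\big(e^{\mu d_\ell\Delta}\zeta_{\sigma_\ell}\big)(x+W_\ell e_3-Y_\ell)\Big).
\end{equation}
Here $v$ runs over the vertices, $y_v\in\R^3$, and $Y_\ell=\sum_{v\succ\ell}y_v$. The time integral is over $0<t_v<t_{v^+}$. The dot denotes the contraction of indices prescribed by the tree, which costs at most $C^n$ in estimates.

By Wick's formula, the expectation of a product of two such expressions is a sum over couples. In it, the pair $\fp=\{\ell,\ell'\}$ contributes the covariance
\begin{equation}\label{cov}
C^L_\fp\big((W_\ell-W_{\ell'})e_3-Y_\ell+Y_{\ell'}\big),\qquad C^L_\fp(x)=\sum_{m\in\Z^3}C_\fp(x+2Lm).
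\end{equation}
By Poisson summation, $C_\fp$ is the inverse Fourier transform on $\R^3$ of $e^{-\mu(d_\ell+d_{\ell'})|k|^2}\Phi^0_{\sigma_\ell}(k)$. Since $\Phi^0_\pm$ are smooth and compactly supported away from the origin,
\begin{equation}\label{covbound}
|C^L_\fp(x)|\leq Ce^{-c\mu(d_\ell+d_{\ell'})}\rho(x_3),\qquad\rho(r):=\sum_{m\in\Z}\jb{r+2Lm}^{-2}.
\end{equation}

The following lemma is the source of all the gain in this paper.

\begin{lemma}[Counting of collisions]\label{lem:count}
Consider a couple of order $n\geq1$ with vertex set $V$. Let $I_v$, $v\in V$, be intervals of length at most $\mu^{-1}$, and let $h_\fp\in\R$. Set
\[
\mathcal J=\int_{\prod I_v}\ \prod_{\fp=\{\ell,\ell'\}}\rho(W_\ell-W_{\ell'}+h_\fp)\,d\mathbf t.
\]
\begin{enumerate}
\item We have $\mathcal J\leq(Cn)^n\mu^{-n}$. If the couple is not leading, then $\mathcal J\leq(Cn)^{n+1}\mu^{1-n}$.
\item Let $V_0\subset V$ be a set of $2m$ vertices that contains all ancestors of its elements. If $|I_v|\leq\theta\leq\mu^{-1}$ for $v\in V_0$, then
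\[
\mathcal J\leq(Cn)^n\mu^{m-n}\theta^m\min\{1,\theta\}^m.
\]
\item If one factor $\rho$ is replaced by $1$, these bounds hold with an additional factor $\mu^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1. The rank of the constraints.} Let $\mathbf M$ be the matrix of the derivatives $\p(W_\ell-W_{\ell'})/\p t_v$, with rows indexed by pairs and columns by vertices. By \eqref{W}, its entries are integers of modulus at most $4$. Let $V_0$ be as in (2), possibly empty. We claim that the columns in $V\setminus V_0$ have rank at least $n-m$.

Let $\dot{\mathbf t}\in\ker\mathbf M$ be supported in $V\setminus V_0$, and let $\dot W_\ell$ be the induced variations of the heights. By \eqref{W}, $\dot W$ determines $\dot{\mathbf t}$. It vanishes on the root lines and on the lines absorbed at vertices of $V_0$. There are $2(n-m)$ other lines, and $\dot W$ is constant on each pair. Hence such vectors $\dot{\mathbf t}$ form a space of dimension at most $n-m$, which proves the claim.

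In particular $\operatorname{rank}\mathbf M\geq n$. If the couple is not leading, $\dot W$ also vanishes on the two partners of the root lines. Then $\dim\ker\mathbf M\leq n-1$ and $\operatorname{rank}\mathbf M\geq n+1$.

{\bf Step 2. Integration.} Let $S\subset V$ be a set of independent columns, and choose $|S|$ rows giving a nonzero minor. This minor has modulus at least $1$. With the other times fixed, we change variables from $(t_v)_{v\in S}$ to the corresponding differences $W_\ell-W_{\ell'}$. Each difference ranges over an interval of length at most $8n/\mu\leq8nL$, on which $\rho$ has integral at most $Cn$. Bounding the unused factors $\rho$ by $C$, we obtain
\begin{equation}\label{S}
\mathcal J\leq C^{n+1}(Cn)^{|S|}\prod_{v\notin S}|I_v|.
\end{equation}
Part (1) follows by taking $|S|=n$ or $|S|=n+1$.

For (2), first choose $n-m$ independent columns in $V\setminus V_0$. The last product in \eqref{S} is then at most $\mu^{m-n}\theta^{2m}$. Alternatively, extend this choice to $n$ independent columns. Then $n$ vertices lie outside $S$, and at most $n-m$ of them are in $V\setminus V_0$. Since $\theta\leq\mu^{-1}$, the product is at most $\mu^{m-n}\theta^m$. This proves (2).

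For (3), note that the constant $1$ has integral at most $8n/\mu$ on the same intervals.
\end{proof}

\subsection{Estimates for the trees}

To treat the linearized equation we also need {\it marked trees}. In a marked tree, one leaf, of sign $\sigma$, is replaced by the deterministic wave
\begin{equation}\label{U}
U^{s,k,\sigma,i}(t,x)=1_{t\geq s}\,S_\sigma(t-s)\big(e^{ik\cdot x}e_i\big),\qquad s\geq0,\quad k\in\Z_L^3,\quad i=1,2,3.
\end{equation}
The ancestors of the marked leaf form the {\it spine}.

\begin{proposition}\label{prop:tree}
Let $|\cT|=n\geq1$ and $\gamma_n(t)=\big(Cn^4\kappa\log^2(2+\mu t)\big)^n$.
\begin{enumerate}
\item If $\cT$ is unmarked, then $\E|u_\cT(t,x)|^2\leq\jb{\mu t}^{-1}\gamma_n(t)$.
\item If $\cT$ is marked by \eqref{U}, has $m$ spine vertices, and $2(n+1)R_0\leq L$, then
\[
\E|u_\cT(t,x)|^2\leq L\,\gamma_n(t)\min\{1,(L/|k|)^m\}.
\]
\end{enumerate}
For a single unmarked leaf, $\E|u_\cT(t,x)|^2\leq Ce^{-c\mu t}$.
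\end{proposition}

\begin{proof}
The last assertion follows from \eqref{covbound}. For the others, we expand $\E|u_\cT|^2$ by \eqref{tree} and Wick's formula. There are at most $(2n+1)^n$ pairings. In the marked case we regard the two marked leaves as a pair. Its contribution has modulus at most $1$, so that Lemma \ref{lem:count}(3) applies. We take $M=3(n+1)R_0$.

{\bf Step 1. Unmarked trees.} Give each vertex the label $j_v=\lfloor\mu t_v\rfloor$, and put $j_{v^+}=j:=\lfloor\mu t\rfloor$ for the top node. Fix all the labels. By \eqref{K1}, $|K(\mu d_v,y)|$ is bounded by a function of $y$ that does not depend on the times and has $L^1$ norm at most
\[
Cn\,\jb{j_{v^+}-j_v}^{-1/2}.
\]
By \eqref{covbound}, each leaf contributes a factor $e^{-cj_{\ell^+}}$. For fixed $\mathbf y$, we drop the ordering of the times and apply Lemma \ref{lem:count}(1), which is uniform in the shifts $h_\fp$. We then integrate in $\mathbf y$ and sum over the labels. This gives
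\begin{equation}\label{labels}
\E|u_\cT(t,x)|^2\leq(Cn^4\kappa)^n\,H_\cT(j)^2,
\end{equation}
where $H_\cT(j)=e^{-cj}$ for a leaf and
\[
H_{(\cT_1,\cT_2)}(j)=\sum_{i=0}^j\jb{j-i}^{-1/2}H_{\cT_1}(i)H_{\cT_2}(i).
\]
Since $\sum_{i\leq j}\jb{j-i}^{-1/2}\jb i^{-1}\leq C\jb j^{-1/2}\log(2+j)$, induction yields
\begin{equation}\label{H}
H_\cT(j)\leq C\big(C\log(2+j)\big)^n\jb j^{-1/2}.
\end{equation}
This proves (1).

{\bf Step 2. Marked trees with $|k|\leq2(n+1)R_0$.} All frequencies are still at most $M$. Hence \eqref{labels} holds with an additional factor $\mu^{-1}\leq L$, and with $H=1$ for the marked leaf. At each spine vertex one of the two subtrees is unmarked and satisfies \eqref{H}. Since $\sum_{i\leq j}\jb{j-i}^{-1/2}\jb i^{-1/2}\leq C$, we get $H_\cT(j)\leq(C\log(2+j))^n$. As $|k|\leq L$, this proves (2) in the present case.

{\bf Step 3. Marked trees with $|k|>2(n+1)R_0$.} The output frequency of each spine vertex now lies within $nR_0\leq|k|/2$ of $k$. At these vertices we may replace $\chi(\xi/M)$ by a cutoff to an annulus $|\xi|\sim|k|$. By Lemma \ref{lem:kernel}, the kernel is then bounded by
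\[
C|k|^4\jb{|k|y}^{-4}e^{-c\mu d_v|k|^2}.
\]
Let $\theta=(\mu\lceil|k|^2\rceil)^{-1}$. We label the spine vertices by $i_v=\lfloor t_v/\theta\rfloor$, which determines $j_v$, and the other vertices by $j_v$ as before. For fixed labels, a spine kernel has a time-independent majorant of $L^1$ norm at most $C|k|e^{-c(i_{v^+}-i_v)}$.

We sum over the labels in the unmarked subtrees attached to the spine, using \eqref{H}, and then over the labels of the spine. For each of the two trees, the total weight is at most
\[
(C|k|)^m\big(Cn\log(2+j)\big)^{n-m}.
\]
We apply Lemma \ref{lem:count}(2) and (3), with $V_0$ the union of the two spines. Including the number of pairings, we obtain
\[
\E|u_\cT(t,x)|^2\leq\mu^{-1}\big(Cn^4\log^2(2+j)\big)^n\,\e^{2n}\mu^{m-n}\big(|k|^2\theta\big)^m\min\{1,\theta\}^m.
\]
Since $|k|^2\theta\leq\mu^{-1}$ and $\theta\leq L/|k|$, this proves (2).
\end{proof}

\subsection{The approximate solution and the linearized operator}

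From now on \eqref{regime} holds and $L_0$ is large in terms of $A$. We set
\[
\Lambda=\log L,\qquad N=\lceil\Lambda\rceil,\qquad T=L^{4A+16},\qquad\eta=\kappa^{1/4}\leq\Lambda^{-6}.
\]
Note that $\eta^N\leq L^{-6\log\Lambda}$ is smaller than any fixed negative power of $L$. For $n\leq2N^2$ and $t\leq T$, the inequality $\kappa^{1/2}\leq\Lambda^{-12}$ gives
\begin{equation}\label{gamma}
\gamma_n(t)\leq\big(C_A\Lambda^{10}\kappa\big)^n\leq(\eta/16)^{2n}.
\end{equation}

For pairs $f=(f_+,f_-)$ we write $B(f,g)=(B_+(f_+,g_-),B_-(f_-,g_+))$, and we use the norms
\[
\|f\|_X=\sum_k\|\hat f(\cdot,k)\|_{L^2(0,T)},\qquad\|f\|_Y=\sum_k\sup_{0\leq t\leq T}|\hat f(t,k)|.
\]
At frequency $k\neq0$, the Duhamel integral in $B$ has a time kernel bounded by $|k|e^{-\mu|k|^2t}$. This function has $L^2$ norm $(2\mu)^{-1/2}$, $L^1$ norm at most $L^2$, and supremum $|k|$. Since $\e\leq1$, it follows that
\begin{align}
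&\|B(f,g)\|_Y+\|B(g,f)\|_Y\leq CL^{1/2}\|f\|_Y\|g\|_X,\label{b1}\\
&\|B(f,g)\|_Y\leq CL^2\|f\|_Y\|g\|_Y,\label{b2}\\
&\|B(f,g)\|_Y\leq CM\|f\|_X\|g\|_X\quad\text{if $f,g$ have frequencies at most $M$}.\label{b3}
\end{align}
Estimate \eqref{b2} also holds on infinite time intervals.

Define the approximate solution, the residual and the linearized operator by
\[
u^a=\sum_{|\cT|\leq N}u_\cT,\qquad r=S(t)\zeta+B(u^a,u^a)-u^a,\qquad\cL w=B(u^a,w)+B(w,u^a).
\]
Here the component $u^a_\sigma$ collects the trees of sign $\sigma$.

\begin{proposition}\label{prop:event}
There are $b=b(A)$ and an event $\Omega$ of probability at least $1-L^{-A}$ on which
\[
\|u^a\|_Y\leq L^b,\qquad\|r\|_Y\leq L^b\eta^N,\qquad\|(I-\cL)^{-1}\|_{Y\to Y}\leq L^b,\qquad\|\hat u^a(T)\|_{\ell^1}\leq L^{-A-4}.
\]
\end{proposition}

\begin{proof}
{\bf Step 1. The approximate solution.} For $n=|\cT|\leq2N^2$, the function $u_\cT$ has at most $(C(n+1)L)^3\leq L^4$ Fourier modes, whether or not $\cT$ is marked. By the Cauchy--Schwarz inequality, Parseval's identity, Proposition \ref{prop:tree} and \eqref{gamma}, an unmarked tree satisfies
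\[
\E\|u_\cT\|_X^2\leq L^{C_A}(\eta/16)^{2n}.
\]
The residual is the sum of $B(u_{\cT_1},u_{\cT_2})$ over $|\cT_1|,|\cT_2|\leq N$ with $|\cT_1|+|\cT_2|\geq N$. Using \eqref{b3} and $\|S(t)\zeta\|_Y\leq\|\hat\zeta\|_{\ell^1}$, we obtain
\begin{equation}\label{e1}
\E\|u^a\|_Y\leq L^{C_A},\qquad\E\|r\|_Y\leq L^{C_A}\eta^N.
\end{equation}
The decay in Proposition \ref{prop:tree}(1) gives
\begin{equation}\label{e2}
\E\|\hat u^a(T)\|_{\ell^1}\leq CL^2(\mu T)^{-1/2}\leq L^{-2A-5}.
\end{equation}

{\bf Step 2. Powers of the linearized operator.} We regard \eqref{U} as a pair whose component of sign $-\sigma$ is zero, and set
\[
Z_m=\sum_{k,\sigma,i}|k|\int_0^T\big\|\cL^mU^{s,k,\sigma,i}\big\|_X\,ds.
\]
For $m\leq N$, the function $\cL^mU^{s,k,\sigma,i}$ is a sum over distinct marked trees with $m$ spine vertices and $m\leq n\leq N(N+1)$ vertices. There are at most $2\cdot8^n$ marked trees with $n$ vertices. Proposition \ref{prop:tree}(2) and \eqref{gamma} show that, for $10\leq m\leq N$,
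\begin{equation}\label{e3}
\E Z_m\leq L^{C_A}\eta^m\sum_{k\in\Z_L^3}|k|\min\{1,(L/|k|)^5\}\leq L^{C_A}\eta^m.
\end{equation}
By the definition of $B$,
\[
\cL w=\sum_{k,\sigma,i}\int_0^TF^i_\sigma(s,k)\,U^{s,k,\sigma,i}\,ds,\qquad|F^i_\sigma(s,k)|\leq C|k|\,\|u^a\|_Y\|w\|_Y.
\]
Hence $\|\cL^{m+1}w\|_X\leq CZ_m\|u^a\|_Y\|w\|_Y$, and \eqref{b1} gives
\begin{equation}\label{e4}
\|\cL^{m+2}\|_{Y\to Y}\leq CL^{1/2}\|u^a\|_Y^2\,Z_m.
\end{equation}

{\bf Step 3. The event $\Omega$.} By Markov's inequality and \eqref{e1}--\eqref{e3}, there are $b_1=b_1(A)$ and an event $\Omega$ of probability at least $1-L^{-A}$ on which
\[
\|u^a\|_Y\leq L^{b_1},\qquad\|r\|_Y\leq L^{b_1}\eta^N,\qquad\|\hat u^a(T)\|_{\ell^1}\leq L^{-A-4},\qquad Z_m\leq L^{b_1}\eta^m\quad(10\leq m\leq N).
\]
On $\Omega$ we have $\|\cL^j\|_{Y\to Y}\leq L^{C_A}$ for all $j\leq N+1$. This follows from \eqref{b2} for $j\leq11$ and from \eqref{e4} for $j\geq12$. Moreover $\|\cL^{N+2}\|_{Y\to Y}\leq L^{C_A}\eta^N\leq\frac12$. The identity
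\[
(I-\cL)^{-1}=\sum_{j=0}^{N+1}\cL^j\,(I-\cL^{N+2})^{-1}
\]
completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

\begin{proof}[Proof of Theorem \ref{thm1}]
We work on the event $\Omega$ of Proposition \ref{prop:event}.

{\bf Step 1. Existence on $[0,T]$.} The function $u=u^a+w$ solves \eqref{mild} if and only if
\[
w=(I-\cL)^{-1}\big(r+B(w,w)\big).
\]
By \eqref{b2}, the right-hand side is a contraction on the ball of radius $2L^{2b}\eta^N$ in $Y$, because $L^{3b+2}\eta^N$ is small. We obtain a solution with
\begin{equation}\label{w}
\|w\|_Y\leq2L^{2b}\eta^N\leq L^{-A-4}.
\end{equation}

{\bf Step 2. Global extension.} We have $\|\hat u(T)\|_{\ell^1}\leq2L^{-A-4}$. By \eqref{b2} on $[T,\infty)$, a second contraction continues the solution for all time, with $\|\hat u(t)\|_{\ell^1}\leq4L^{-A-4}$ for $t\geq T$. The result is a bounded mild solution with smooth data. By the standard parabolic theory it is smooth and unique.

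{\bf Step 3. Proof of \eqref{stab}.} For $t\geq T$, the estimate follows from Step 2 and $\E\|S(t)\zeta\|_{L^\infty}\leq CL^2e^{-c\mu T}$. For $t\leq T$ we use hypercontractivity \cite[Chapter 5]{J}: a polynomial $F$ of degree $d$ in Gaussian variables satisfies
\begin{equation}\label{hyper}
(\E|F|^p)^{1/p}\leq(p-1)^{d/2}(\E|F|^2)^{1/2},\qquad p\geq2.
\end{equation}
Take $p=\Lambda$ and $1\leq n=|\cT|\leq N$. Bernstein's inequality bounds $\|u_\cT(t)\|_{L^\infty}$ by $C(CnL)^{3/p}\leq C$ times the $L^p$ average of $u_\cT(t)$ over $Q_L$. Proposition \ref{prop:tree}(1) therefore gives
\[
\E\|u_\cT(t)\|_{L^\infty}\leq C\Lambda^{(n+1)/2}\big(C_A\Lambda^6\kappa\big)^{n/2}\jb{\mu t}^{-1/2}\leq\big(C_A\Lambda^8\kappa\big)^{n/2}\jb{\mu t}^{-1/2}.
\]
Since $\Lambda^8\kappa\leq\kappa^{2/3}$, the sum over all these trees is at most $C_A\kappa^{1/3}\jb{\mu t}^{-1/2}\leq\kappa^{1/4}\jb{\mu t}^{-1/2}$. Together with \eqref{w}, this proves \eqref{stab}.
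\end{proof}

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}

In this section $t=\tau/\mu$, and constants may also depend on $\tau$, $\varphi$, $A$ and the order considered.

\subsection{Expansion of the spectrum}

By homogeneity and Wick's formula, two trees with $|\cT|+|\cT'|=2n$ satisfy
\[
\E\sum_k\varphi(k)\,\hat u_\cT(t,k)\,\hat u_{\cT'}(t,k)^*=\E\big[\varphi(D)u_\cT(t,x)\otimes u_{\cT'}(t,x)\big]=\e^{2n}\sum_\cC I_\cC.
\]
The sum is over the couples built on $(\cT,\cT')$. The quantity $I_\cC$ is the integral of the kernels $K$ and the covariances \eqref{cov}, with one more convolution against the Schwartz kernel of $\varphi(D)$. It does not depend on $\e$. If $|\cT|+|\cT'|$ is odd, the expectation vanishes. We define
\begin{equation}\label{coef}
\Phi^{L,\mu}_{\sigma,n}[\varphi](\tau)=\sum_{\cC\text{ of order $n$ and sign $\sigma$}}\mu^nI_\cC.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}(1)]
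By \eqref{gamma} and \eqref{hyper}, $\E|u^a(t,x)|^4\leq C$. By \eqref{w}, replacing $u$ by $u^a$ in $\Phi^L_\sigma[\varphi]$ costs $O(L^{-A})$. By the Cauchy--Schwarz inequality, removing $1_\Omega$ then costs $O(L^{-A/2})$.

We now expand $u^a$ in trees. For large $L$, the terms of order $n\leq J$ give exactly the sum in \eqref{expansion}. The finitely many terms with $J<n<2J+2$ are $O(\kappa^{J+1})$ by Proposition \ref{prop:tree}(1), since $\log(2+\mu t)\leq C$. By \eqref{gamma}, the remaining terms are bounded by
\[
C\sum_{n\geq2J+2}(2n+1)(\eta/4)^{2n}\leq C\kappa^{J+1}.\qedhere
\]
\end{proof}

\subsection{The large-box limit of a couple}

Let $\cC$ be a leading couple of order $n\geq1$ and sign $\sigma$. For each non-root pair $\fp=\{\ell,\ell'\}$, we introduce a slow and a fast variable,
\[
w_\fp=\mu W_\ell,\qquad r_\fp=W_\ell-W_{\ell'}.
\]
For the root pair we put $w_\fp=\sigma\tau$ and $r_\fp=0$. By \eqref{W}, $\mu^nd\mathbf t=4^{-n}dw\,dr$. At each vertex $v$, a line of a pair $\fp_+$ of sign $+$ meets a line of a pair $\fp_-$ of sign $-$. Again by \eqref{W},
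\begin{equation}\label{slow}
\mu t_v=\tau_v(w)+O(\mu|r|),\qquad\tau_v(w):=\tfrac12\big(w_{\fp_+}-w_{\fp_-}\big).
\end{equation}

Each $\tau_v$ is a nonconstant affine function of $w$. So is $\tau_{v^+}-\tau_v$, unless $v$ and $v^+$ involve the same two pairs. In that case we call $v$ and $v^+$ {\it simultaneous}, and $t_{v^+}-t_v$ is a linear function of $r$ alone. Let $\mathcal D$ be the set of $(w,r)$ that satisfy the ordering conditions, expressed through $r$ for simultaneous vertices and through the $\tau_v$ otherwise. Its projection on the $w$ variables is bounded.

Give the two leaves of each pair the wave vectors $k_\fp$ and $-k_\fp$, and let $k_v$ be the sum of the wave vectors of the leaves below the node $v$. We define the matrix $\cA(\mathbf k,w)$ as follows:
\begin{itemize}
\item at each vertex $v$, apply the bilinear map
\begin{equation}\label{vertex}
(f,g)\mapsto-i(k_v\cdot g)P_{k_v}f;
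\end{equation}
\item multiply by $e^{-(\tau_{v^+}-\tau_v)|k_v|^2}$ for each node, where $\tau_\ell=0$ for leaves and $\tau_{v^+}=\tau$ at the top;
\item contract the two leaves of each pair with $\Phi^0_\pm(k_\fp)$.
\end{itemize}
The function $\cA$ is continuous and compactly supported in $\mathbf k$. We write $k$ for the total wave vector of the first tree.

\begin{lemma}\label{lem:limit}
Let $\mu\to0$ and $\mu L\to\infty$. If $\cC$ is not leading, then $\mu^nI_\cC\to0$. If $\cC$ is leading, then $\mu^nI_\cC$ converges to
\begin{equation}\label{limit}
I^\infty_\cC=\lim_{h\downarrow0}\ 4^{-n}\iint_{\mathcal D}e^{-h\|r\|}\int\varphi(k)\,e^{i\sum_\fp r_\fp k_{\fp,3}}\,\cA(\mathbf k,w)\prod_\fp\frac{dk_\fp}{(2\pi)^3}\ dw\,dr,
\end{equation}
where $\|r\|$ is any norm. If there are no simultaneous vertices, then $\mathcal D=\mathcal D'\times\R^n$ and
\begin{equation}\label{limit2}
I^\infty_\cC=(16\pi^2)^{-n}\int_{\mathcal D'}\int\varphi(k)\,\cA(\mathbf k,w)\,\frac{dk_{\rm root}}{(2\pi)^3}\prod_{\fp\neq\rm root}\delta(k_{\fp,3})\,dk_\fp\ dw.
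\end{equation}
\end{lemma}

\begin{proof}
We have $|K(s,y)|\leq C\jb y^{-4}$ for all $s\geq0$, and $[0,t]$ is covered by boundedly many intervals of length $\mu^{-1}$. For a non-leading couple, Lemma \ref{lem:count}(1) gives $\mu^n|I_\cC|\leq C\mu$. For a leading couple, the same lemma shows that $\mu^n$ times the time integral is bounded by a fixed integrable function of $\mathbf y$. It therefore suffices to pass to the limit for fixed $\mathbf y$.

We use the variables $(w,r)$. On the domain of integration $w$ is bounded and $|r_\fp|\leq2\tau/\mu=o(L)$. By \eqref{covbound}, the integrand is then bounded by $C_{\mathbf y}\prod_\fp\jb{r_\fp}^{-2}$. The kernel $K$ is continuous in $s$, and $C^L_\fp-C_\fp\to0$ locally uniformly. By \eqref{slow}, the indicator of the ordered region tends to $1_{\mathcal D}$ almost everywhere. Dominated convergence yields a limit that is an absolutely convergent integral in $(\mathbf y,w,r)$.

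We may thus insert $e^{-h\|r\|}$ and let $h\downarrow0$. For $h>0$, we write each $C_\fp$ as a Fourier integral and integrate in $\mathbf y$, which restores the symbols of the kernels. This gives \eqref{limit}. If there are no simultaneous vertices, take $\|r\|=\sum|r_\fp|$. The integrals in $r_\fp$ produce Poisson kernels converging to $2\pi\delta(k_{\fp,3})$, and \eqref{limit2} follows.
\end{proof}

For order $0$ the limit is that of a Riemann sum. Theorem \ref{thm2}(2) follows, with $\Phi_{\sigma,n}[\varphi]$ equal to the sum of $I^\infty_\cC$ over the leading couples of order $n$.

\subsection{Regular couples and the kinetic equation}

\begin{lemma}\label{lem:regular}
The sum of $I^\infty_\cC$ over the regular couples of order $n$ and sign $\sigma$ equals $\Phi^{\kin}_{\sigma,n}[\varphi](\tau)$.
\end{lemma}

\begin{proof}
{\bf Step 1. Adapted variables.} In a regular couple, each non-root pair $\fp=\{\ell,\ell'\}$ is absorbed by a single parent pair. The pairs thus form a rooted tree, and the vertices $a(\ell),a(\ell')$ have the same slow time $\tau_\fp$. We use the variables $\tau_\fp$ and $\tilde r_\fp=t_{a(\ell)}-t_{a(\ell')}$. By \eqref{W}, they are related to $(w,r)$ by a triangular change of variables, and $4^{-n}dw\,dr=\prod d\tau_\fp\,d\tilde r_\fp$. We take $\|r\|=\sum|\tilde r_\fp|$ in \eqref{limit}.

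The leaves of the two subtrees absorbed at $a(\ell)$ and $a(\ell')$ are exactly those of $\fp$ and its descendants. These subtrees therefore carry opposite total wave vectors, $q_\fp$ and $-q_\fp$. Summing \eqref{W} along the lines, we see that the phase in \eqref{limit} equals
\[
\sum_\fp2\sigma_\ell\,q_{\fp,3}\,\tilde r_\fp.
\]

{\bf Step 2. The recursion.} Let $\Phi^h_{\sigma,n}(\tau,k)$ be the density in $k$ of the sum over regular couples, before the limit $h\downarrow0$. Then $\Phi^h_{\sigma,0}=e^{-2\tau|k|^2}\Phi^0_\sigma$.

For $n\geq1$, let $\fp$ be the last pair absorbed by the root pair, at the slow time $\tau'$. It is unique for almost every $w$. The pair $\fp$ and its descendants form a regular couple of sign $-\sigma$, and the remaining lines form one of sign $\sigma$. Both are observed at time $\tau'$, and their orders add up to $n-1$. After $\tau'$ the two root lines carry $\pm k$, which gives the factor $e^{-2(\tau-\tau')|k|^2}$. Put
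\[
D^h_\sigma(q_3)=\int_0^\infty e^{-hr-2i\sigma q_3r}\,dr=\frac1{h+2i\sigma q_3},
\]
and let $\Psi$ and $\Phi$ be the contributions of the two smaller couples. There are three cases.
\begin{itemize}
\item Each root line absorbs one member of $\fp$. Then $\tilde r_\fp$ runs over $\R$, and \eqref{vertex} gives
\[
2\operatorname{Re}D^h_\sigma(q_3)\,\big(k\cdot\Psi(q)k\big)P_k\Phi(k-q)P_k.
\]
\item The first root line absorbs both members. Let $\ell$ be the one absorbed later, so that $\tilde r_\fp>0$. The wave vector of this root line changes from $k$ to $k-q$ and back to $k$. Since $\Psi(q)q=0$, we get
\[
-D^h_\sigma(q_3)\,\big(k\cdot\Psi(q)k\big)P_kP_{k-q}P_k\Phi(k).
\]
\item The second root line absorbs both members. After integration in $q$, this gives the term $-\Phi\Gamma^*$, because the fields are real.
\end{itemize}
This decomposition is a bijection. If $\mathcal Q^h_\sigma$ denotes \eqref{Q} with $D^h_\sigma$ in place of $D_\sigma$, we conclude that
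\begin{equation}\label{rec}
\Phi^h_{\sigma,n}(\tau)=\sum_{n_1+n_2=n-1}\int_0^\tau e^{-2(\tau-\tau')|k|^2}\mathcal Q^h_\sigma\big(\Phi^h_{-\sigma,n_1},\Phi^h_{\sigma,n_2}\big)(\tau')\,d\tau'.
\end{equation}
For $h=0$ this is the recursion that defines $\Phi^{\kin}_{\sigma,n}$. Lemma \ref{lem:WKE} allows us to let $h\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(3)]
By Lemma \ref{lem:regular}, it suffices to show that leading couples of order at most $2$ are either regular or contribute zero. Let the root pair have sign $\sigma$. If all other pairs have sign $-\sigma$, they can only be absorbed by the root pair, and the couple is regular. This covers order $1$.

In the only remaining case of order $2$, there is a pair $\fp$ of sign $-\sigma$ and a non-root pair $\fp'$ of sign $\sigma$. Both members of $\fp'$ are absorbed by $\fp$. If both members of $\fp$ are absorbed by the root pair, the couple is regular. Otherwise exactly one of them is, and the subtree absorbed with it contains all four leaves of $\fp$ and $\fp'$. Its total wave vector is zero, so \eqref{vertex} vanishes at its top vertex.
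\end{proof}

\subsection{Recollisions and the proof of Theorem \ref{thm3}}

\begin{proof}[Proof of Theorem \ref{thm3}]
{\bf Step 1. Reduction to four packets.} Call a pair {\it crossing} if it has one leaf in each tree. The output wave vector $k$ is the sum of the wave vectors of the crossing pairs. By \eqref{example}, each of these lies within $\delta$ of $\pm e_1$ if its sign is $+$, and within $\delta$ of $\pm e_2$ if its sign is $-$. To reach the support of $\varphi_*$, at least four crossing pairs are needed.

Hence all couples of order at most $2$ contribute zero. At order $3$ all four pairs are crossing: two have sign $+$ and wave vectors near $e_1$, and two have sign $-$ and wave vectors near $e_2$. On this configuration $\varphi_*(k)=1$. We apply Theorem \ref{thm2} with $J=3$, noting that $L^{-4}=o(\kappa^3)$, together with Lemmas \ref{lem:regular} and \ref{lem:WKE}. This gives
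\begin{equation}\label{third}
\kappa^{-3}\Phi^L_+[\varphi_*]\to\Phi_{+,3}[\varphi_*],\qquad\kappa^{-3}\Phi^{\kin}_+[\varphi_*]\to\Phi^{\kin}_{+,3}[\varphi_*].
\end{equation}

{\bf Step 2. The three histories.} Denote the pairs of sign $+$ by $a_0$ (the root) and $a_1$, and those of sign $-$ by $b_1,b_2$. By \eqref{slow}, $a_i$ meets $b_j$ at the slow time $s_{ij}=\frac12(w_{a_i}-w_{b_j})$. We number $b_1,b_2$ so that $s_{01}<s_{02}$, and write
\[
s_{11}=s,\qquad s_{12}=s+\alpha,\qquad s_{01}=s+\beta,\qquad s_{02}=s+\alpha+\beta,\qquad\alpha>0.
\]
Then $dw=8\,ds\,d\alpha\,d\beta$.

Given these times, a tree is determined by specifying which line absorbs which. Write $[f;g]$ for a vertex at which $f$ absorbs $g$. The line $a_1$ is absorbed by $b_1$ or $b_2$, which must then be absorbed by $a_0$. The other line of sign $-$ is absorbed by $a_0$ or $a_1$. Of these four possibilities, $[a_0;[b_1;[a_1;b_2]]]$ requires $s_{12}<s_{11}$ and is excluded. There remain
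\[
\cT_{\rm I}=\big[[a_0;[b_1;a_1]];b_2\big],\qquad\cT_{\rm II}=\big[[a_0;b_1];[b_2;a_1]\big],\qquad\cT_{\rm III}=\big[a_0;[b_2;[a_1;b_1]]\big].
\]
For both $\cT_{\rm I}$ and $\cT_{\rm III}$, the ordering conditions say exactly that $(s,\alpha,\beta)\in\Sigma_\tau$. For $\cT_{\rm II}$ they define a bounded region.

A leading couple is a choice of two of these trees. It has no simultaneous vertices, and it is regular exactly when the two trees are the same. For $X\in\{{\rm I},{\rm II},{\rm III}\}$, let $V_X$ be the real vector obtained from $\cT_X$ as follows. Put the vector $\xi^\perp$ on each leaf of wave vector $\xi$, apply \eqref{vertex} without the factor $-i$, and multiply by the damping factors and by the indicator of the ordering region. By \eqref{limit2} and Lemma \ref{lem:regular},
\begin{equation}\label{interf}
\begin{aligned}
\tr\Phi_{+,3}[\varphi_*]&=\iint\big|V_{\rm I}+V_{\rm II}+V_{\rm III}\big|^2\,d\nu_\delta\,ds\,d\alpha\,d\beta,\\
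\tr\Phi^{\kin}_{+,3}[\varphi_*]&=\iint\big(|V_{\rm I}|^2+|V_{\rm II}|^2+|V_{\rm III}|^2\big)\,d\nu_\delta\,ds\,d\alpha\,d\beta.
\end{aligned}
\end{equation}
Here $\nu_\delta$ is a finite positive measure on the four wave vectors. It is a constant times the product of the four bumps $\psi$, three of them restricted to the plane $k_3=0$. Its mass is nonzero because $\psi$ is radial. After normalization, it concentrates at $(e_1,e_1,e_2,e_2)$ as $\delta\to0$.

{\bf Step 3. The amplitudes.} The $V_X$ are bounded and continuous in the wave vectors, so it suffices to evaluate them at this point. All vectors are now horizontal. The leaves $a_i$ have wave vector $(1,0)$ and value $(0,1)$. The leaves $b_j$ have wave vector $(0,1)$ and value $(-1,0)$. Using $[f;g]=(\xi\cdot g)P_\xi f$, where $\xi$ is the total wave vector, we find
\[
\begin{array}{c|c|c}
\text{subtree}&\xi&\text{value}\\\hline
{[a;b]}&(1,1)&(\frac12,-\frac12)\\[2pt]
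{[b;a]}&(1,1)&(-\frac12,\frac12)\\[2pt]
{[a;[b;a]]}&(2,1)&(\frac15,-\frac25)\\[2pt]
{[b;[a;b]]}&(1,2)&(\frac25,-\frac15)\\[2pt]
\cT_{\rm I}&(2,2)&(-\frac35,\frac35)\\[2pt]
\cT_{\rm II}&(2,2)&(0,0)\\[2pt]
\cT_{\rm III}&(2,2)&(-\frac15,\frac15)
\end{array}
\]
Up to the last vertex, the damping exponent is $4s+6\alpha+4\beta$ for $\cT_{\rm I}$ and $4s+4\alpha+6\beta$ for $\cT_{\rm III}$. After the last vertex it is $8(\tau-s-\alpha-\beta)$ for both. Therefore
\[
V_{\rm I}=3e^{-2\alpha}V,\qquad V_{\rm II}=0,\qquad V_{\rm III}=e^{-2\beta}V,\qquad V=1_{\Sigma_\tau}\,e^{-8\tau+4(s+\alpha+\beta)}\big(-\tfrac15,\tfrac15\big).
\]

We insert this in \eqref{interf}. For small $\delta$ the kinetic coefficient is positive, and
\[
\lim_{\delta\to0}\mathcal R_\delta(\tau)=\frac{\int|V|^2\big(3e^{-2\alpha}+e^{-2\beta}\big)^2}{\int|V|^2\big(9e^{-4\alpha}+e^{-4\beta}\big)}.
\]
By the symmetry between $\alpha$ and $\beta$, this is \eqref{ratio}. It is greater than $1$ for every $\tau>0$, and it tends to $(3+1)^2/(9+1)=8/5$ as $\tau\to0$. Together with \eqref{third}, this proves the theorem.
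\end{proof}

\section{Appendix}

\subsection{Kernel estimates}

\begin{lemma}\label{lem:kernel}
The kernel $K(s,y)$ is continuous in $s\geq0$ and satisfies \eqref{K1}. Let $\chi_1$ be a fixed smooth cutoff supported in $\frac14\leq|\xi|\leq2$. If $\chi(\xi/M)$ is replaced by $\chi_1(\xi/\lambda)$, the kernel is bounded by $C\lambda^4\jb{\lambda y}^{-4}e^{-cs\lambda^2}$.
\end{lemma}

\begin{proof}
Continuity in $s$ follows from the Fourier integral. The symbol $\xi\otimes P_\xi$ is smooth away from the origin and homogeneous of degree one. Rescaling and integrating by parts gives the second bound.

For \eqref{K1}, put $\varrho=M^{-1}+\sqrt s$ and decompose the symbol dyadically. The same integration by parts bounds the kernel of the piece $|\xi|\sim2^l$ by $C2^{4l}(1+2^l|y|)^{-5}(1+2^l\varrho)^{-5}$. The sum over $l\in\Z$ is at most $C(\varrho+|y|)^{-4}$.
\end{proof}

\subsection{The kinetic equation}

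For $0<\vartheta<1$, let $\mathcal X^\vartheta$ be the space of Hermitian matrix functions with $\Phi(k)k=0$ and
\[
\|\Phi\|_\vartheta=\sup_k\jb k^{10}\|\Phi\|_{C^\vartheta(B(k,1))}<\infty.
\]
We set $D^0_\sigma=D_\sigma$ and $\mathcal Q^0_\sigma=\mathcal Q_\sigma$.

\begin{lemma}\label{lem:WKE}
Let $\tau_0>0$. For sufficiently small $\kappa$, equation \eqref{WKE} has a solution in $L^\infty([0,\tau_0];\mathcal X^{1/2})$, unique in a fixed ball. It is the sum of the convergent series $\sum\kappa^n\Phi^{\kin}_{\sigma,n}$, whose coefficients are given by \eqref{rec} with $h=0$. Moreover, $\Phi^h_{\sigma,n}(\tau)\to\Phi^{\kin}_{\sigma,n}(\tau)$ uniformly in $k$ as $h\downarrow0$.
\end{lemma}

\begin{proof}
We first show that, uniformly for $0\leq h\leq1$,
\begin{equation}\label{Qbound}
\big\|\jb k^{-2}\mathcal Q^h_\sigma(\Psi,\Phi)\big\|_\vartheta\leq C_\vartheta\|\Psi\|_\vartheta\|\Phi\|_\vartheta.
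\end{equation}
In the first term of \eqref{Q}, $2\operatorname{Re}D^h_\sigma$ is a positive measure of mass $\pi$. The factor $k_ik_jP_k\otimes P_k$ has local Lipschitz norm at most $C\jb k^2$, and
\[
\jb q^{-10}\jb{k-q}^{-10}\leq C\jb k^{-10}\big(\jb q^{-10}+\jb{k-q}^{-10}\big).
\]
Integrating first in $(q_1,q_2)$, we obtain the bound for this term.

For the other two terms, we use $\Psi(q)q=0$ to write $\Gamma=P_kG(k)P_k$, where
\[
G(k)=\sum_{i,j}\int D^h_\sigma(q_3)\,\Psi_{ij}(q)\,(k-q)_i(k-q)_jP_{k-q}\,\frac{dq}{(2\pi)^3}.
\]
The function $\xi_i\xi_jP_\xi$ has a Lipschitz gradient. The distributions $D^h_\sigma$ are uniformly bounded on decaying H\"older functions, and converge on them to $D_\sigma$. Hence $|G|+|\nabla G|\leq C\jb k^2\|\Psi\|_\vartheta$. Also $G(0)=0$, again because $\Psi(q)q=0$. So $\Gamma$ has local Lipschitz norm at most $C\jb k^2\|\Psi\|_\vartheta$, and \eqref{Qbound} follows. The same formulas show that $\mathcal Q^h_\sigma(\Psi,\Phi)\to\mathcal Q_\sigma(\Psi,\Phi)$ pointwise.

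Integration against $e^{-2(\tau-\tau')|k|^2}$ on $[0,\tau_0]$ gains the factor $\jb k^{-2}$ in these norms. The Duhamel form of \eqref{WKE} is therefore a quadratic equation with a bounded bilinear term. For small $\kappa$ it is solved by contraction, and the solution is a convergent power series in $\kappa$.

Finally, for fixed $n$ the functions $\Phi^h_{\sigma,n}$ have a common compact support and are bounded in $\mathcal X^{1/2}$. For such a family, pointwise convergence implies convergence in $\mathcal X^{1/4}$. The last assertion follows by induction on $n$, using \eqref{Qbound} with $\vartheta=\frac14$.
\end{proof}

\end{document}
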